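\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{tikz-cd}
\usepackage[colorlinks]{hyperref}

\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}

\theoremstyle{plain}
\newtheorem{atheorem}{Theorem}
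\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{Spaces of links and smooth structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that homeomorphic smooth manifolds have weakly equivalent spaces of knots and links, with the possible exception of certain closed nonorientable $4$-manifolds. This answers a question of Viro for all orientable $4$-manifolds, whatever the fundamental group, and a question of Arone and Szymik in every dimension other than $4$. We leave the exceptional case open, but we show that it contains exotic pairs which embedding calculus does distinguish.
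\end{abstract}

\maketitle

\section{Introduction}

This paper concerns how much the space $\Emb^s(\sqcup_kS^1,M)$ of smooth links remembers about the smooth structure of $M$. Viro \cite{Viro} proposed the algebraic topology of the space of knots as a source of invariants of smooth $4$-manifolds, and Arone and Szymik \cite{AS} asked, in every dimension, whether its homotopy type can detect exotic structures. We show that it cannot, outside of one family of possible exceptions.

\begin{atheorem}\label{athm:main}
Let $M$ and $M'$ be homeomorphic smooth $n$-manifolds. If $n=4$, suppose that no component of $M$ is both closed and nonorientable. Then, for every $k\geq0$,
\[\Emb^s(\sqcup_kS^1,M)\simeq\Emb^s(\sqcup_kS^1,M').\]
\end{atheorem}

Arone and Szymik proved that the spaces of knots in homeomorphic closed $n$-manifolds have the same $(2n-7)$-type \cite[Theorem A]{AS}. Knudsen and Kupers obtained the whole homotopy type for simply connected compact $4$-manifolds \cite[Theorem A]{KnK}. They show that embedding calculus sees only the \emph{formally smooth} structure of a manifold, that is, the vector bundle refinement of its topological tangent bundle. Their method gives nothing new for $n\geq5$, where this refinement determines the smooth structure. For $n=4$, it applies to a homeomorphism $\varphi$ when the Casson--Sullivan, or relative Kirby--Siebenmann, invariant $\ks(\varphi)\in H^3(M;\Z/2)$ vanishes. This invariant can be nonzero on orientable manifolds \cite{Galvin}. The four-dimensional part of Theorem \ref{athm:main} follows from the next result, which weakens the requirement on $\ks(\varphi)$.

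\begin{atheorem}\label{athm:4d}
Let $\varphi\colon M\to M'$ be a homeomorphism of smooth $4$-manifolds. If $w_1(M)\cup\ks(\varphi)=0$ in $H^4(M;\Z/2)$, then $\Emb^s(\sqcup_kS^1,M)\simeq\Emb^s(\sqcup_kS^1,M')$ for every $k\geq0$.
\end{atheorem}

Both theorems start from the same reduction. To a topological $n$-manifold $M$ we attach a space $V(M)$ of \emph{lines} in $M$, which are embedded copies of $\R^n$ equipped with the structure of an associative algebra. A smooth structure affects the space of links only through a map $S(TM)\to V(M)$ from the unit tangent bundle. For $n\geq5$, this map is a topological invariant because it can be built from radial lines. For $n=4$, the main point is Theorem \ref{thm:pi3}, which says that the map is unchanged by the generator of $\pi_3(\Top(4)/\Or(4))$. We represent this generator by Freedman's contractible manifold bounded by the Poincar\'e sphere, and we use an algebraic substitute for the family of chords joining pairs of its boundary points.

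The reduction is a variant of the pullback square of Boavida de Brito and Weiss \cite{BW}, and of the smoothing theory for embedding calculus of Krannich and Kupers \cite{KrK}. Lemma \ref{lem:morita} plays the role of the operadic Alexander trick in those papers; see also \cite{DH}. The idea that embedding calculus cannot tell a contractible manifold from a disc is taken from Galatius and Randal-Williams \cite{GRW} and from \cite{KrK}.

We do not know whether the hypothesis of Theorem \ref{athm:4d} can be removed. The following result shows that something does change in its absence. It concerns a pair of manifolds shown to be homeomorphic by Kreck \cite{Kreck}.

\begin{atheorem}\label{athm:pin}
Let $N=\RP^4\#K3$ and $M=\RP^4\#11(S^2\times S^2)$. Then $T_2\Emb^s(N,M)=\varnothing$, and hence $T_\infty\Emb^s(N,M)=\varnothing$.
\end{atheorem}

Thus, embedding calculus does distinguish some exotic $4$-manifolds, and simple connectivity cannot be dropped from \cite[Theorem B]{KnK}. The proof applies Atiyah duality to the second stage of the tower, as Krannich, Kupers, and Mezher \cite{KKM} did for exotic spheres.

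\tableofcontents

\section{Preliminaries}

In this section, we fix notation and state the results from the literature on which Theorems \ref{athm:main} and \ref{athm:4d} depend. We work with $\infty$-categories, so pullbacks, pushouts, and fibres are homotopical. Manifolds are second countable. They have no boundary unless we say otherwise; nothing is lost, since passing to the interior does not change the weak homotopy type of a space of links.

\subsection{Discs}
Write $\cM^t_n$ for the $\infty$-category of topological $n$-manifolds and open embeddings, and $\cM^s$ for that of smooth manifolds of any dimension and smooth embeddings. Both are symmetric monoidal under disjoint union, and the unit $\varnothing$ is initial. A \emph{disc} is a manifold homeomorphic to a Euclidean space, and $\cD_n\subseteq\cM_n^t$ is the full subcategory of finite disjoint unions of discs. We use two standard facts; see \cite{Kister}, \cite[\S5.4]{HA}, and \cite[\S\S3.2--3.3]{KnK}.

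\begin{enumerate}
\item[(D1)] Every embedding between $n$-discs is an equivalence, and $n$-discs form the $\infty$-groupoid $B\Top(n)$. The space of $n$-discs equipped with an embedding into an $n$-manifold $M$ is equivalent to $M$, and its map to $B\Top(n)$ classifies the topological tangent bundle. If $M$ is smooth, the same construction with standard smooth discs gives a lift $\tau_M\colon M\to B\Or(n)$ of this map.
\item[(D2)] For a finite set $S$, evaluation at the origins gives a pullback square
\[\begin{tikzcd}
\Emb(\sqcup_S\R^d,M)\rar\dar&\Emb(\R^d,M)^S\dar\\
\Conf_S(M)\rar&M^S.
\end{tikzcd}\]
This holds for smooth embeddings when $d\leq n$, and for topological embeddings when $d=n$.
\end{enumerate}

\subsection{Embedding calculus for links}
Let $\cI$ be the $\infty$-category of finite disjoint unions of copies of $\R$ and orientation-preserving smooth embeddings. Its mapping spaces have contractible components, so it is equivalent to an ordinary category: that of finite sets and maps with linearly ordered fibres. This is the symmetric monoidal envelope of the associative operad. In particular, $\R$ is an associative algebra in $\cI$.

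A smooth manifold $M$ determines the presheaf $\E_M=\Emb^s(-,M)$ on $\cI$. For a closed oriented $1$-manifold $L$, let $\mathcal{O}(L)$ be the poset of open subsets that are finite disjoint unions of intervals. It comes with a functor to $\cI$.

\begin{theorem}[Goodwillie--Klein--Weiss \cite{GW,GK}]\label{thm:gkw}
If $\dim M\geq4$, then the map $\Emb^s(L,M)\to\holim_{U\in\mathcal{O}(L)}\E_M(U)$ is a weak equivalence.
\end{theorem}

\subsection{Smoothing theory}
The next statement is found in \cite[Essay V, \S5]{KS} for $m\geq5$ and in \cite[Theorem 8.7A]{FQ} for $m=4$.

\begin{theorem}[Kirby--Siebenmann, Quinn]\label{thm:stability}
For $m\geq4$, the stabilisation map $\Top(m)/\Or(m)\to\Top/\Or$ is $(m+1)$-connected. For $i\leq4$, the group $\pi_i(\Top/\Or)$ is $\Z/2$ if $i=3$ and is trivial otherwise.
\end{theorem}

Consequently, two lifts to $B\Or(4)$ of a map from a $4$-complex $K$ to $B\Top(4)$ have a difference class in $H^3(K;\Z/2)$, which vanishes exactly when they are homotopic as lifts. For a homeomorphism $\varphi\colon M\to M'$ of smooth $4$-manifolds, $\ks(\varphi)$ is the difference class of $\tau_M$ and $\tau_{M'}\varphi$.

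\begin{theorem}[Freedman \cite{Freedman}]\label{thm:freedman}
The Poincar\'e homology sphere $P$ bounds a compact contractible topological $4$-manifold $W$. The lift to $B\Or(4)$ given by the product smooth structure on a collar of $P$ does not extend over $W$.
\end{theorem}

The second sentence holds because the union of $W$ and the $E_8$-plumbing is a closed spin manifold of signature $\pm8$, whose Kirby--Siebenmann invariant is nonzero \cite[\S10.2]{FQ}.

\section{Lines in topological manifolds}

The aim of this section is to isolate the part of a smooth structure on which the presheaf $\E_M$ depends. The outcome is the criterion of Corollary \ref{cor:criterion}.

\subsection{Lines}
\begin{definition}
A \emph{line} is an associative algebra in $\cD_n$ whose underlying manifold is a disc. We write $\cA_n$ for the $\infty$-groupoid of lines. For a topological $n$-manifold $M$, we write $V(M)$ for the space of lines $A$ equipped with an embedding $A\to M$ of manifolds.
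\end{definition}

By (D1), we have $V(M)\simeq M\times_{B\Top(n)}\cA_n$. In particular, $V_n:=V(\R^n)$ is the fibre of $\cA_n\to B\Top(n)$, as a space with an action of $\Top(n)$. We will need no information about its homotopy type.

If $T$ is an $(n-1)$-disc, then $T\times\R$ is a line, using the algebra structure on $\R$. Letting $T$ range over Euclidean vector spaces gives a commuting square
\begin{equation}\label{eq:linear}
\begin{tikzcd}
B\Or(n-1)\rar\dar&\cA_n\dar\\
B\Or(n)\rar&B\Top(n).
\end{tikzcd}
\end{equation}
For smooth $M$, we identify $S(TM)$ with the space of Euclidean vector spaces $T$ equipped with a smooth open embedding $T\times\R\to M$. The identification records the direction of the core $\{0\}\times\R$ at the origin. Forgetting smoothness defines a map
\[\sigma_M\colon S(TM)\lra V(M).\]
By (D1), it is obtained by pulling back $B\Or(n-1)\to B\Or(n)\times_{B\Top(n)}\cA_n$ along $\tau_M$.

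\subsection{The presheaf of embedded intervals}
For a space $X$, let $X^\bullet$ be the presheaf $\sqcup_S\R\mapsto X^S$ on $\cI$. Restriction to components gives a map $F\to F(\R)^\bullet$, natural in the presheaf $F$.

\begin{construction}\label{con:presheaf}
Let $\cC$ be a symmetric monoidal $\infty$-category, let $B$ be a space, and let $a\colon B\to\Alg(\cC)$ be a family of associative algebras. Write $\cI_B\to\cI$ for the right fibration corresponding to $B^\bullet$. It is the envelope of the product of the associative operad with the cocartesian operad on $B$. By \cite[Theorem 2.4.3.18 and \S2.2.4]{HA}, the family $a$ therefore determines a functor $\cI_B\to\cC$ sending $b\in B^S$ to $\bigotimes_{s\in S}a(b_s)$, naturally in all of the data. For $M\in\cC$, the composite right fibration $\cI_B\times_\cC\cC_{/M}\to\cI_B\to\cI$ corresponds to a presheaf $F(a,M)$ with
\[F(a,M)(\sqcup_S\R)\simeq\hocolim_{b\in B^S}\Map_\cC\Big(\bigotimes_{s\in S}a(b_s),M\Big).\]
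\end{construction}

Taking $\cC=\cM^t_n$ and the tautological family over $B=\cA_n$, we obtain a presheaf $\mathbb{P}_M$ with $\mathbb{P}_M(\R)=V(M)$. It depends only on the topological manifold $M$.

\begin{proposition}\label{prop:pullback}
For a smooth $n$-manifold $M$, there is a pullback square of presheaves on $\cI$
\[\begin{tikzcd}
\E_M\rar\dar&\mathbb{P}_M\dar\\
S(TM)^\bullet\rar{\sigma_M^\bullet}&V(M)^\bullet.
\end{tikzcd}\]
\end{proposition}

\begin{proof}
Apply Construction \ref{con:presheaf} to the family $T\mapsto T\times\R$ of algebras in $\cM^s$ parametrised by $B\Or(n-1)$. Call the resulting presheaf $G$, so that $G(\R)=S(TM)$. The inclusions of cores $\R\to T\times\R$ are maps of algebras, and they induce a map $G\to\E_M$. This map is an equivalence on $\R$. By (D2), the maps $G(\sqcup_S\R)\to G(\R)^S$ and $\E_M(\sqcup_S\R)\to\E_M(\R)^S$ are compatibly pulled back from $\Conf_S(M)\to M^S$. Hence $G\to\E_M$ is an equivalence.

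Forgetting smoothness gives a map $G\to\mathbb{P}_M$, which is $\sigma_M$ on $\R$. It remains to see that $G\to\mathbb{P}_M\times_{V(M)^\bullet}G(\R)^\bullet$ is an equivalence. We may check this on $\sqcup_S\R$, and over each point of $B\Or(n-1)^S$ separately. There, the claim is that
\[\begin{tikzcd}
\Emb^s(\sqcup_S\R^n,M)\rar\dar&\Emb^t(\sqcup_S\R^n,M)\dar\\
\Emb^s(\R^n,M)^S\rar&\Emb^t(\R^n,M)^S
\end{tikzcd}\]
is a pullback square, which again follows from (D2).
\end{proof}

\subsection{A criterion}
Let $Q_n$ be the $\infty$-groupoid of spaces $X$ over $V_n$ with $X\simeq S^{n-1}$. The group $\Top(n)$ acts on $Q_n$, and we write $\cQ_n\to B\Top(n)$ for the associated fibration. A lift to $\cQ_n$ of a map $K\to B\Top(n)$ amounts to a space over $K\times_{B\Top(n)}\cA_n$ whose fibres over $K$ are homotopy $(n-1)$-spheres. Thus, the square \eqref{eq:linear} defines a map
\[\lambda\colon B\Or(n)\lra\cQ_n\]
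over $B\Top(n)$, and the lift $\lambda\tau_M$ classifies $\sigma_M$. We denote the induced map on fibres by
\[\ell\colon\Top(n)/\Or(n)\lra Q_n.\]

\begin{corollary}\label{cor:criterion}
Let $\varphi\colon M\to M'$ be a homeomorphism of smooth $n$-manifolds with $n\geq4$. If $\lambda\tau_M$ and $\lambda\tau_{M'}\varphi$ are homotopic as lifts to $\cQ_n$, then $\E_M\simeq\E_{M'}$, and $\Emb^s(L,M)\simeq\Emb^s(L,M')$ for every closed $1$-manifold $L$.
\end{corollary}

\begin{proof}
The homeomorphism identifies $\mathbb{P}_M$ with $\mathbb{P}_{M'}$. The homotopy provides an equivalence $S(TM)\simeq S(TM')$ over $V(M)\simeq V(M')$. Now apply Proposition \ref{prop:pullback} and Theorem \ref{thm:gkw}.
\end{proof}

\section{Links in dimensions other than 4}

Here we prove Theorem \ref{athm:main} for $n\neq4$. Let $\Top(S^{n-1})$ be the group of homeomorphisms of the sphere, regarded as a subgroup of $\Top(n)$ by radial extension. It contains $\Or(n)$.

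\begin{lemma}\label{lem:radial}
The map $\lambda$ factors through $B\Or(n)\to B\Top(S^{n-1})$, as a map over $B\Top(n)$.
\end{lemma}

\begin{proof}
Let $Y\simeq S^{n-1}$ be the space of topological $(n-1)$-discs $T$ with an embedding $i\colon T\to S^{n-1}$. Send such a disc to the line $T\times\R$, embedded in $\R^n$ by $(x,t)\mapsto e^t\,i(x)$. This defines a $\Top(S^{n-1})$-equivariant map $Y\to V_n$, and so a map $B\Top(S^{n-1})\to\cQ_n$ over $B\Top(n)$.

Let $Y^s$ be the analogous space of smoothly embedded Euclidean vector spaces. The forgetful map $Y^s\to Y$ is an $\Or(n)$-equivariant equivalence. The same formula defines an $\Or(n)$-equivariant map $Y^s\to S(T\R^n)$, which is an equivalence because it is the unit radial vector field along $S^{n-1}$. Its composite with $\sigma_{\R^n}$ is $Y^s\to Y\to V_n$. Since $\lambda$ classifies the $\Or(n)$-equivariant map $\sigma_{\R^n}$, the lemma follows.
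\end{proof}

\begin{lemma}\label{lem:connected}
For $n\geq5$, the space $\Top(n)/\Top(S^{n-1})$ is $n$-connected.
\end{lemma}

\begin{proof}
The groups $\Or(n)$ and $\Top(S^{n-1})$ act transitively on $S^{n-1}$, with stabilisers $\Or(n-1)$ and $\Top(n-1)$. So the first map in
\[\Top(n-1)/\Or(n-1)\lra\Top(S^{n-1})/\Or(n)\lra\Top(n)/\Or(n)\]
is an equivalence. The composite is the stabilisation map, since the complement of a ray in $\R^n$ is $\Top(n-1)$-equivariantly diffeomorphic to $\R^{n-1}\times\R$. It is $n$-connected by Theorem \ref{thm:stability}, applied with $m=n-1$ and $m=n$. Hence the second map is $n$-connected, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{athm:main} for $n\neq4$]
For $n\leq3$, homeomorphic manifolds are diffeomorphic \cite{Moise,Munkres}. Suppose that $n\geq5$, and choose a homeomorphism $\varphi\colon M\to M'$. As $M$ is an $n$-dimensional complex, Lemma \ref{lem:connected} shows that $\tau_M$ and $\tau_{M'}\varphi$ become homotopic as lifts to $B\Top(S^{n-1})$. By Lemma \ref{lem:radial}, they become homotopic as lifts to $\cQ_n$, and Corollary \ref{cor:criterion} applies.
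\end{proof}

\section{Links in dimension 4}

Lemma \ref{lem:connected} fails for $n=4$, and this section supplies a replacement for it. Most of the work goes into the following statement.

\begin{theorem}\label{thm:pi3}
The map $\ell\colon\Top(4)/\Or(4)\to Q_4$ is zero on $\pi_3$.
\end{theorem}

Throughout, $P$ and $W$ are as in Theorem \ref{thm:freedman}. We fix an open collar $P\times[0,\infty)\subseteq W$, and we give $C:=P\times(0,\infty)$ the product smooth structure. We write $\mathring W$ for the interior of $W$, and $\sigma$ for the composite of $\sigma_C$ with $V(C)\to V(\mathring W)$. The plan is to factor $\sigma$ through a single $3$-sphere.

\subsection{Contractible manifolds and bimodules}
Let $\cC\subseteq\cM^t_4$ be the full subcategory of finite disjoint unions of contractible manifolds.

\begin{lemma}\label{lem:adjoint}
The inclusion $\cD_4\subseteq\cC$ has a right adjoint $\rho$. If $X$ is contractible, then $\rho X$ is a disc.
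\end{lemma}

\begin{proof}
Let $X$ be a contractible $4$-manifold and choose an embedding $\R^4\subseteq X$. For a finite set $F\subseteq\R^4$, the inclusion $\R^4\setminus F\subseteq X\setminus F$ is a map of simply connected spaces, and it is a homology isomorphism by excision. By induction over the Fadell--Neuwirth fibrations, $\Conf_S(\R^4)\to\Conf_S(X)$ is an equivalence for every finite set $S$. The map $\Emb^t(\R^4,\R^4)\to\Emb^t(\R^4,X)$ is an equivalence by (D1). So, by (D2), $\Emb^t(U,\R^4)\to\Emb^t(U,X)$ is an equivalence for all $U\in\cD_4$. For a disconnected object of $\cC$, choose a disc in each component and apply this argument to the components separately.
\end{proof}

The inclusion is symmetric monoidal, so the adjunction lifts to algebras and bimodules \cite[Corollary 7.3.2.7]{HA}. Thus, if $A_0$ and $A_1$ are lines and $X$ is a contractible $(A_0,A_1)$-bimodule, then the disc $\rho X$ is an $(A_0,A_1)$-bimodule. Any bimodule map from a disc to $X$ lifts uniquely to $\rho X$, and the lift is an equivalence by (D1).

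Let $\cB$ be the $\infty$-groupoid of triples $(A_0,X,A_1)$ consisting of two lines and a bimodule whose underlying manifold is a disc. Taking regular bimodules defines a map $s\colon\cA_4\to\cB$, with $s(A)=(A,A,A)$.

\begin{lemma}\label{lem:morita}
The map $s\colon\cA_4\to\cB$ is an equivalence.
\end{lemma}

\begin{proof}
It is a section of $(A_0,X,A_1)\mapsto A_0$, so it suffices to show that the fibre of this projection over a line $A$ is contractible. Bimodules are right modules in the $\infty$-category $\mathrm{LMod}_A(\cD_4)$ of left modules \cite[Theorem 4.3.2.7]{HA}. As the unit $\varnothing$ is initial, the free module $A=A\sqcup\varnothing$ is initial in $\mathrm{LMod}_A(\cD_4)$. If a left module $X$ is a disc, then the unique map $A\to X$ is an equivalence by (D1). So the choice of $X$ as a left module is contractible, and we may take $X=A$.

For $U\in\cD_4$, we have $\Map_{\mathrm{LMod}_A}(A\sqcup U,A)\simeq\Map_{\cD_4}(U,A)$. Hence the left module $A$ has an endomorphism algebra $A'$, whose underlying manifold is the disc $A$. A right action of $A_1$ on this module is the same as a map of algebras $A_1\to A'$ \cite[\S4.7.1]{HA}. If $A_1$ is a line, every such map is an equivalence, again by (D1). The fibre is therefore the space of lines equipped with an equivalence to $A'$, which is contractible.
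\end{proof}

Let $\cB(\mathring W)$ be the space of objects $(A_0,X,A_1)$ of $\cB$ equipped with an embedding $X\to\mathring W$. Acting on the unique map $\varnothing\to X$ gives embeddings $A_i\to X\to\mathring W$. These define a span
\begin{equation}\label{eq:span}
V(\mathring W)\xleftarrow{\ p_0\ }\cB(\mathring W)\xrightarrow{\ p_1\ }V(\mathring W).
\end{equation}
By Lemma \ref{lem:morita}, $s$ induces an equivalence $V(\mathring W)\to\cB(\mathring W)$, and the unit laws give homotopies $p_is\simeq\id$. In this way, we identify \eqref{eq:span} with the constant span on $V(\mathring W)$, and its pushout with $V(\mathring W)$.

\subsection{Pairs of boundary points}
We recall how a collar gives rise to a bimodule.

\begin{construction}\label{con:collar}
The bimodule operad has the following topological model, with colours $a_0$, $m$, and $a_1$. The operations with output $a_i$ have all inputs $a_i$, and they are the orientation-preserving embeddings $\sqcup\R\to\R$. An operation with output $m$ has one input $m$ and $k_i$ inputs $a_i$, and it consists of
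\begin{enumerate}
\item an increasing embedding $h\colon[0,1]\to[0,1]$ which is the identity near $1$,
\item an orientation-preserving embedding $\sqcup_{k_0}\R\to(0,h(0))$, and
\item an orientation-reversing embedding $\sqcup_{k_1}\R\to(0,h(0))$.
\end{enumerate}
The images in (2) and (3) may overlap. The components of this space of operations are contractible, and they are indexed by pairs of linear orders, as required.

Let $Y$ be a manifold with a closed collar $\partial Y\times[0,1]$, and let $T_0$ and $T_1$ be disjoint open discs in $\partial Y$. The operad acts on $(T_0\times\R,\mathring Y,T_1\times\R)$. Here $h$ acts on $\mathring Y$ through the collar coordinate, and the embeddings (2) and (3) place copies of $T_i\times\R$ in the vacated part of the collar. This bimodule depends continuously on the embeddings of the $T_i$. It is natural for open embeddings $Y\to Y'$ that are products on the collars and send the complement of one collar to the complement of the other.
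\end{construction}

For a smooth $3$-manifold $N$, let $E_k(N)\simeq\Conf_k(N)$ be the space of ordered $k$-tuples of three-dimensional Euclidean vector spaces with disjoint smooth embeddings into $N$. Define $Z(N)$ to be the pushout of the span
\[E_1(N)\xleftarrow{\ \pr_0\ }E_2(N)\xrightarrow{\ \pr_1\ }E_1(N).\]
Let $\nu_0,\nu_1\colon E_1(P)\to S(TC)$ send $T\subseteq P$ to the embedding $T\times\R\to P\times(0,1)$ given by an increasing, respectively decreasing, diffeomorphism $\R\to(0,1)$. These are the inward and outward normal directions.

Construction \ref{con:collar} sends $(T_0,T_1)\in E_2(P)$ to the bimodule $(T_0\times\R,\mathring W,T_1\times\R)$. Applying $\rho$, and remembering the counit $\rho\mathring W\to\mathring W$, gives a map
\[\Theta\colon E_2(P)\lra\cB(\mathring W).\]
The counit is a bimodule map, so $p_i\Theta(T_0,T_1)$ is the line $T_i\times\R$ placed in the collar as in (2) or (3). In other words, we have homotopies $p_i\Theta\simeq\sigma\nu_i\pr_i$. The triple $(\sigma\nu_0,\Theta,\sigma\nu_1)$ is thus a map of spans to \eqref{eq:span}, and on pushouts it induces a map
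\[\theta\colon Z(P)\lra V(\mathring W).\]

\begin{lemma}\label{lem:sphere}
Every smooth embedding $\R^3\to P$ induces an equivalence $Z(\R^3)\to Z(P)$, and both spaces are equivalent to $S^3$.
\end{lemma}

\begin{proof}
The space $Z(\R^3)$ is the suspension of $\Conf_2(\R^3)\simeq S^2$. Write $\pi=\pi_1(P)$. The diagonal has codimension $3$ in $P\times P$, so $\pi_1\Conf_2(P)=\pi\times\pi$. By van Kampen's theorem, $\pi_1Z(P)$ is the pushout of the two projections $\pi\leftarrow\pi\times\pi\to\pi$, which is trivial. It remains to check homology.

Let $p$ be the image of the origin. For $N=\R^3$ or $P$, there is a map of spans from $\{p\}\leftarrow N\setminus\{p\}\to N$ to $N\leftarrow\Conf_2(N)\to N$. It induces a map $c(N)\to Z(N)$, where $c(N)$ is the mapping cone of $N\setminus\{p\}\to N$. For $N=\R^3$, this is an equivalence. For $N=P$, the space $P\setminus\{p\}$ is acyclic, so the left legs of both spans are homology equivalences. The right-hand copy of $P$ then maps to both pushouts by homology equivalences, so $c(P)\to Z(P)$ is a homology equivalence. Finally, $c(\R^3)\to c(P)$ is a homology equivalence by excision.
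\end{proof}

\subsection{Chords}
We now compare $\theta$ with $\sigma$. Choose a Riemannian metric on $P$, and identify $S(TC)$ with $S(TP\oplus\R)$.

\begin{proposition}\label{prop:chords}
There is a map $u\colon S(TP\oplus\R)\to Z(P)$ such that $\theta u\simeq\sigma$ and such that the restriction of $u$ to each fibre $S(T_pP\oplus\R)$ is an equivalence.
\end{proposition}

\begin{proof}
For a smooth $3$-manifold $N$, a \emph{chord} is a three-dimensional Euclidean vector space $T$ with a smooth embedding $j\colon T\times[0,3]\to N\times[0,\infty)$ such that
\[j(x,t)=(j_0(x),t)\quad\text{and}\quad j(x,3-t)=(j_1(x),t)\qquad\text{for }t\in[0,1],\]
and such that $j(T\times(1,2))\subseteq N\times(1,\infty)$. Let $K(N)$ be the space of chords. It maps to $E_2(N)$ by $j\mapsto(j_0,j_1)$. Write $Z'(N)$ for the pushout of $E_1(N)\leftarrow K(N)\to E_1(N)$, so that there is a map $\iota\colon Z'(N)\to Z(N)$.

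Precomposing a chord with an orientation-preserving embedding $\R\to(0,3)$ gives a point of $S(T(N\times(0,\infty)))$. The space of these embeddings is contractible. Among them are embeddings with images $(0,1)$ and $(2,3)$, which give $\nu_0(j_0)$ and $\nu_1(j_1)$. Sliding along the chord therefore defines a map
\[\gamma\colon Z'(N)\lra S(T(N\times(0,\infty))),\]
which traces out the unit velocity of the core of each chord. Both $\iota$ and $\gamma$ are natural for open embeddings of $N$.

\smallskip
\emph{Step 1. For $N=P$, we have $\theta\iota\simeq\sigma\gamma$.} By the naturality of Construction \ref{con:collar}, a chord $j$ is a map of bimodules
\[(T\times\R,\ T\times(0,3),\ T\times\R)\lra(T\times\R,\ \mathring W,\ T\times\R),\]
where the target is formed using $j_0$ and $j_1$. The source is a disc. So $j$ identifies it with the result of applying $\rho$ to the target, compatibly with the maps to $\mathring W$, and naturally in $j\in K(P)$.

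The source is the product of $T$ with the bimodule $(\R,(0,3),\R)$ in $\cI$. There, the left action inserts intervals on the left and the right action inserts them on the right, in both cases preserving orientation. As $\cI$ is equivalent to an ordinary category, any increasing diffeomorphism $d\colon\R\to(0,3)$ identifies this bimodule with the regular one. Hence, on $K(P)$, the map $\Theta$ is homotopic to $j\mapsto s\sigma(j\circ(\id_T\times d))$.

Apply $p_i$ to this homotopy, and combine it with the homotopies $p_is\simeq\id$ and $p_i\Theta\simeq\sigma\nu_i\pr_i$. We get a path in $V(\mathring W)$ from $\sigma\nu_i(j_i)$ to $\sigma(j\circ(\id_T\times d))$. Along it, the line $T\times\R$ is constant. Its embedding varies by composing $j\circ(\id_T\times-)$ with a path of orientation-preserving embeddings $\R\to(0,3)$ that does not depend on $j$, since all of the identifications above were made in $\cI$. Such a path is unique up to contractible choice, so it agrees with the one used to define $\gamma$. Thus, the two maps of spans from $E_1(P)\leftarrow K(P)\to E_1(P)$ to \eqref{eq:span} which induce $\theta\iota$ and $\sigma\gamma$ are homotopic.

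\smallskip
\emph{Step 2. The linear model.} Fix a smooth embedding $\kappa=(\kappa_1,\kappa_2)\colon\R\times[0,3]\to\R\times[0,\infty)$ as an arch-shaped band satisfying the conditions on a chord. We arrange that its core runs from $(-1,0)$ to $(1,0)$, with unit velocity turning monotonically from $(0,1)$ through $(1,0)$ to $(0,-1)$. Let $T$ be a three-dimensional Euclidean vector space. A unit vector $v\in S(T)$ determines the chord
\[(w+rv,t)\longmapsto(w+\kappa_1(r,t)v,\ \kappa_2(r,t)),\qquad w\perp v,\]
in $T\times[0,\infty)$. This gives an $\Or(T)$-equivariant map $S(T)\to K(T)$. As $E_1(T)$ is contractible, we obtain an $\Or(T)$-equivariant map from the suspension of $S(T)$,
\[u_T\colon S(T\oplus\R)\lra Z'(T).\]
Under the equivalence $S(T(T\times(0,\infty)))\simeq S(T\oplus\R)$, the composite $\gamma u_T$ sends each meridian to itself. It is therefore equivariantly homotopic to the identity. The composite $\iota u_T$ is an equivalence, being the suspension of the equivalence $S(T)\to\Conf_2(T)$ given by $v\mapsto(-v,v)$.

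\smallskip
\emph{Step 3. Globalisation.} A tubular neighbourhood of the diagonal gives a continuous family of smooth embeddings $e_p\colon T_pP\to P$, with $e_p(0)=p$ and with derivative the identity at $0$. Pushing the maps $u_{T_pP}$ forward along the $e_p$ gives a map $u'\colon S(TP\oplus\R)\to Z'(P)$. By Step 2, $\gamma u'$ is homotopic to our identification of $S(TP\oplus\R)$ with $S(TC)$. Set $u=\iota u'$. Then $\theta u\simeq\sigma\gamma u'\simeq\sigma$ by Step 1. On the fibre over $p$, the map $u$ is the composite $S(T_pP\oplus\R)\to Z(T_pP)\to Z(P)$, which is an equivalence by Step 2 and Lemma \ref{lem:sphere}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pi3}]
Trivialise the topological tangent bundle of the contractible manifold $\mathring W$. This identifies $V(\mathring W)$ with $V_4$, and it turns $\tau_C$ into a map $c\colon P\to\Top(4)/\Or(4)$. The composite $\ell c\colon P\to Q_4$ classifies the family of spaces over $V_4$ given by
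\[p\longmapsto\big(\sigma\colon S(T_pP\oplus\R)\to V_4\big).\]
By Proposition \ref{prop:chords}, the map $u$ is an equivalence from this family to the constant family with value $\theta\colon Z(P)\to V_4$. Hence $\ell c$ is nullhomotopic.

Let $P_0$ be the complement of an open ball in $P$, and let $q\colon P\to P/P_0=S^3$ be the collapse map. Since $P_0$ has the homotopy type of a $2$-complex and $\Top(4)/\Or(4)$ is $2$-connected, we have $c\simeq xq$ for some $x\in\pi_3(\Top(4)/\Or(4))=\Z/2$. By Theorem \ref{thm:freedman}, $c$ is essential, so $x$ is the generator. Consider the exact sequence of pointed sets
\[[\Sigma P_0,Q_4]\lra\pi_3(Q_4)\xrightarrow{\ q^*\ }[P,Q_4].\]
Its first term is trivial, because the suspension of the acyclic complex $P_0$ is contractible. As $q^*\ell_*(x)=[\ell c]$ is trivial, we conclude that $\ell_*(x)=0$.
\end{proof}

\subsection{Proof of Theorems \ref{athm:main} and \ref{athm:4d}}
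What remains is obstruction theory.

\begin{proof}[Proof of Theorem \ref{athm:4d}]
Write $\tau=\tau_M$ and $\tau'=\tau_{M'}\varphi$. By Corollary \ref{cor:criterion}, it suffices to show that the lifts $\lambda\tau$ and $\lambda\tau'$ are homotopic. For this, we may assume that $M$ is connected.

If $M$ is not closed, replace it by a homotopy equivalent complex of dimension at most $3$. We may assume that $\tau$ and $\tau'$ agree on the $2$-skeleton. On each $3$-cell they then differ by an element of $\pi_3(\Top(4)/\Or(4))$, and $\lambda\tau$ and $\lambda\tau'$ differ by its image under $\ell$. This image vanishes by Theorem \ref{thm:pi3}.

If $M$ is closed, represent the Poincar\'e dual of $\ks(\varphi)$ by a smoothly embedded circle $\Gamma$. We have
\[\langle w_1(M),[\Gamma]\rangle=\langle w_1(M)\cup\ks(\varphi),[M]\rangle=0.\]
So $\Gamma$ has a tubular neighbourhood $U\cong S^1\times D^3$ on which $TM$ is trivial. A trivialisation identifies lifts over $U$ to $B\Or(4)$ and to $\cQ_4$ with maps from $U$ to $\Top(4)/\Or(4)$ and to $Q_4$, respectively, and it makes $\tau$ constant. Let $\tau''$ agree with $\tau$ outside $U$, and let it be given on $U$ by
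\[S^1\times D^3\lra D^3/\partial D^3\xrightarrow{\ x\ }\Top(4)/\Or(4),\]
where $x$ is the generator of $\pi_3$. The difference class of $\tau$ and $\tau''$ is the image of the Thom class of $U$, which is $\ks(\varphi)$. Hence $\tau''\simeq\tau'$. On the other hand, Theorem \ref{thm:pi3} provides a based nullhomotopy of $\ell x$, which gives a homotopy $\lambda\tau''\simeq\lambda\tau$ supported in $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{athm:main} for $n=4$]
On an orientable component we have $w_1=0$, and on a component that is not closed we have $H^4(-;\Z/2)=0$. So every homeomorphism $M\to M'$ satisfies the hypothesis of Theorem \ref{athm:4d}.
\end{proof}

\section{Closed nonorientable 4-manifolds}

In this final section, we prove Theorem \ref{athm:pin} and relate it to the case that we have left open.

\subsection{Proof of Theorem \ref{athm:pin}}
For smooth $d$-manifolds $N$ and $M$, recall that $T_2\Emb^s(N,M)$ is the space of maps from $\Emb^s(-,N)$ to $\Emb^s(-,M)$, as presheaves on the full subcategory of $\cM^s$ spanned by unions of at most two copies of $\R^d$ \cite[\S2.1]{KnK}. The idea behind the next proposition comes from \cite[\S4]{KKM}. We give the short argument, since we need it for maps not assumed to be invertible.

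\begin{proposition}\label{prop:pin}
Let $N$ and $M$ be closed connected smooth $4$-manifolds such that $T_2\Emb^s(N,M)\neq\varnothing$. For every tangential $\Pin^+$-structure on $M$, there is one on $N$ with $[N]=[M]$ in $\Omega_4^{\Pin^+}$.
\end{proposition}

\begin{proof}
The $\Or(4)$-space $\Emb^s(\R^4,M)$ determines $M$ together with its tangent bundle. Taking homotopy orbits by $\Or(4)^2$ on two discs, and using the embeddings between one disc and two discs, we also extract from the presheaf the square
\[\begin{tikzcd}
S(TM)\rar\dar&\Conf_2(M)\dar\\
M\rar{\Delta}&M\times M.
\end{tikzcd}\]
It is the pushout square of a tubular neighbourhood of the diagonal. A point of $T_2\Emb^s(N,M)$ therefore gives a map $f\colon N\to M$, an isomorphism $TN\cong f^*TM$, and a compatible map of squares. Write $\hat f\colon N^{-TN}\to M^{-TM}$ for the induced map of Thom spectra.

Twist the square by the pullback of $-TM$ from the first factor. The cofibre of the right vertical map is then identified with that of the left, which is $\Sigma^\infty M_+$. We obtain a map
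\[e_M\colon M^{-TM}\wedge M_+\lra\Sigma^\infty M_+\lra\mathbb{S}\]
with $e_M\circ(\hat f\wedge f_+)\simeq e_N$. This is the pairing of Atiyah duality \cite{Atiyah}. Its adjoint is an equivalence from $M^{-TM}$ to the dual of $\Sigma^\infty M_+$, and it takes the Pontryagin--Thom class $c_M\in\pi_0(M^{-TM})$ to the augmentation $\Sigma^\infty M_+\to\mathbb{S}$. Let $g\colon M^{-TM}\to N^{-TN}$ correspond to the dual of $f_+$. Then $g\hat f\simeq\id$ and $g(c_M)=c_N$.

By the Thom isomorphism, $f$ is injective on mod $2$ homology. In particular, it has nonzero degree mod $2$, so it is also surjective on mod $2$ homology by Poincar\'e duality. Thus $\hat f$ and $g$ are $2$-local equivalences. Since $g(\hat f(c_N)-c_M)=0$, the class $\hat f(c_N)-c_M$ has odd order.

A $\Pin^+$-structure on $TM$ defines a homomorphism $\pi_0(M^{-TM})\to\Omega_4^{\Pin^+}$. It sends $c_M$ to $[M]$, and it sends $\hat f(c_N)$ to the class of $N$ with the pulled-back structure. The target is $\Z/16$ \cite[Theorem 5.2]{KT}, so the two classes agree.
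\end{proof}

\begin{proof}[Proof of Theorem \ref{athm:pin}]
In $\Omega_4^{\Pin^+}=\Z/16$, the two $\Pin^+$-structures on $\RP^4$ represent $\pm1$, the $K3$ surface represents $8$, and $S^2\times S^2$ represents $0$ \cite[\S5]{KT}. So the two structures on $M$ represent $\pm1$, while the two structures on $N$ represent $\pm9$. Proposition \ref{prop:pin} now shows that $T_2\Emb^s(N,M)$ is empty.
\end{proof}

\subsection{The remaining case}
\begin{remark}
No homeomorphism between the manifolds of Theorem \ref{athm:pin} satisfies the hypothesis of Theorem \ref{athm:4d}. Indeed, the obstruction argument in the proof of Theorem \ref{athm:4d} uses only that $\ell$ is zero on $\pi_3$. The same is true of $\Top(4)/\Or(4)\to G/\Or$, since $\pi_3(G/\Or)=0$. A homeomorphism of closed $4$-manifolds with $w_1\cup\ks(\varphi)=0$ therefore has trivial smooth normal invariant, and so it preserves $\Pin^+$-bordism classes.
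\end{remark}

Theorem \ref{athm:pin} concerns four-dimensional discs, and it does not imply that the spaces of links differ. For any homeomorphism of closed connected $4$-manifolds, the proof of Theorem \ref{athm:4d} shows that $\lambda\tau_M$ and $\lambda\tau_{M'}\varphi$ are homotopic away from a point. They thus differ by an element of $\pi_4(Q_4)$ on the top cell. When $w_1\cup\ks(\varphi)\neq0$, we have not been able to decide whether this element can be chosen to vanish.

\begin{question}
Are the spaces of knots in $\RP^4\#K3$ and in $\RP^4\#11(S^2\times S^2)$ weakly equivalent?
\end{question}

\end{document}
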